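\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\newtheorem*{key}{Key Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bm}{\partial_M}
\newcommand{\Mod}{\mathrm{Mod}(S)}
\newcommand{\T}{\mathcal{T}}
\newcommand{\teich}{\mathcal{T}(S)}
\newcommand{\C}{\mathcal{C}(S)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\dist}{\operatorname{dist}}

\title[Morse boundaries and Menger compacta]{Morse Boundaries of Mapping Class Groups\\ and Menger Compacta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the homeomorphism type of the Morse boundary of the mapping class group, and of Teichm\"uller space, for every surface of genus $g\leq 3$ with $p$ punctures and $3g+p\geq 5$. It is the direct limit of a sequence of Menger compacta of dimension $3g+p-4$, each a $Z$-set in the next. In particular, a compact metrizable space embeds in this boundary if and only if its dimension is at most $3g+p-4$. For $g\geq 4$ we show that every compact metrizable space of dimension at most $2g+p-2$ embeds, and that none of dimension greater than $4g+p-6$ does.
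\end{abstract}

\maketitle

\section{Introduction and Background}

The Morse boundary $\bm X$ of a proper geodesic space, introduced by Cordes \cite{Cor}, is a quasi-isometry invariant that generalizes the Gromov boundary. Its points are asymptotic classes of Morse geodesic rays. It is topologized as a direct limit of compact strata, one for each refined Morse gauge. The main examples in \cite{Cor} are the mapping class group $\Mod$ and the Teichm\"uller space $\teich$ of a surface of finite type. Cordes proved that these two have homeomorphic Morse boundaries. He also deduced from a construction of Leininger and Schleimer \cite{LS} that every sphere embeds in $\bm\teich$ for a suitable surface $S$.

Since then the Morse boundary has been identified for right-angled Artin groups and cusped hyperbolic $3$-manifold groups by Charney, Cordes and Sisto \cite{CCS}, and for closed $3$-manifold groups by Zbinden \cite{Zb}. Less is known about mapping class groups. Cordes and Hume \cite{CoH} gave a uniform bound on the dimension of the strata, and Chaika and Hensel \cite{CH} proved that $\bm\Mod$ is path connected when the genus is large enough. In this paper we identify $\bm\Mod$ in genus at most three.

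Let $\mu^n$ be the $n$-dimensional universal Menger compactum; for $n=1$ this is the Menger curve. A closed subset of $\mu^n$ is a \emph{$Z$-set} if the identity map is a uniform limit of maps that miss it. By analogy with \cite{CCS}, we call the direct limit of a sequence $M_1\subset M_2\subset\cdots$ of copies of $\mu^n$, each a $Z$-set in the next, the \emph{$\omega$-Menger space of dimension $n$}. Up to homeomorphism it does not depend on the sequence (Proposition \ref{prop:menger}).

Throughout, $S$ is an orientable surface of genus $g$ with $p$ punctures, and $\xi=3g-3+p\geq 2$. A \emph{compactum} is a compact metrizable space. We set
$$e=\begin{cases}0 & \text{if } g\leq 3,\\ g-2 & \text{if } g\geq 4,\end{cases}\qquad\qquad m=\xi-1-e.$$
An individual stratum depends on many choices, and we do not try to describe it. We show instead that partial embeddings can always be extended inside a larger stratum.

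\begin{key}
Let $B$ be a compactum of dimension at most $m$ and let $A\subset B$ be closed. Every embedding of $A$ into a stratum of $\bm\Mod$ extends to an embedding of $B$ into a stratum.
\end{key}

We also show that the strata have dimension at most $\xi-1+e$. When $e=0$ the two numbers agree, and this determines the boundary.

\begin{main}
If $g\leq 3$, then $\bm\Mod$ and $\bm\teich$ are homeomorphic to the $\omega$-Menger space of dimension $3g+p-4$. Consequently,
\begin{enumerate}
\item a compactum embeds in $\bm\teich$ if and only if its dimension is at most $3g+p-4$; and
\item two such surfaces have homeomorphic Morse boundaries if and only if their Teichm\"uller spaces have the same dimension.
\end{enumerate}
If $g\geq 4$, then every compactum of dimension at most $2g+p-2$ embeds in $\bm\teich$, and no compactum of dimension greater than $4g+p-6$ does.
\end{main}

For example, the closed surfaces of genus two and three give the $\omega$-Menger spaces of dimension $2$ and $5$. The braid group on $k\geq 4$ strands, modulo its center, gives the one of dimension $k-3$. We do not determine the homeomorphism type when $g\geq4$; Remark \ref{rem:higher} says what is missing.

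The closest earlier work concerns a different space, the Gromov boundary of the curve complex, which Klarreich \cite{Kla} identified with the space of ending laminations. Hensel and Przytycki \cite{HP} showed that for the five-punctured sphere it is the N\"obeling curve. Gabai \cite{Gab} showed that it is a N\"obeling space for all spheres with at least five punctures, and that it is highly connected and highly locally connected for all $S$. The connectivity theorem is an essential input here. It does not apply directly to the Morse boundary, because a compact family of ending laminations need not be Morse, let alone uniformly Morse.

In Section \ref{sec:action} we describe the Morse boundary in terms of the curve complex. In Section \ref{sec:vanishing} we prove a vanishing theorem for homology and cohomology with supports that are bounded in the curve complex. In genus two and three this goes beyond the range given by the virtual cohomological dimension, and the genus three case uses real algebraic curves. In Section \ref{sec:compact} we deduce a dimension bound and a general position property for compact sets of ending laminations. The idea of reading the dimension of a boundary from cohomology comes from Bestvina and Mess \cite{BM}. In Section \ref{sec:morse} we turn general position into uniformly Morse embeddings and prove the Main Theorem.

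\subsection{Basic Definitions and Theorems}
The curve complex $\C$ has hyperbolic $1$-skeleton \cite{MM1}, and $\Mod$ acts on it acylindrically \cite{Bow}. We write $Z$ for its Gromov boundary, which is separable and complete in a visual metric.

\begin{thm}[Gabai \cite{Gab}]\label{thm:gabai}
The space $Z$ is $(\xi-2)$-connected, locally $(\xi-2)$-connected, and finite-dimensional.
\end{thm}

Finite-dimensionality also follows from \cite{BB}. We use the following standard consequences of local connectivity (see \cite{Hu}), which hold uniformly near any compact subset of $Z$. In dimensions at most $\xi-2$, small singular cycles bound small chains, and close maps of a finite complex are joined by a small homotopy. By the usual induction, close augmentation-preserving chain maps are joined by a small chain homotopy.

Fix a torsion-free subgroup $\Gamma$ of finite index in $\Mod$. When $g\geq 2$ we choose it as follows. Let $S_g$ be the closed surface and let $\Gamma_g<\mathrm{Mod}(S_g)$ be the kernel of the action on $H_1(S_g;\Z/4)$. Take $\Gamma$ to be the preimage of $\Gamma_g$ in the pure mapping class group of $S$. We then have the Birman exact sequence \cite{FM}
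\begin{equation}\label{birman}
1\to P\to\Gamma\to\Gamma_g\to 1,
\end{equation}
where $P$ is the fundamental group of the space of ordered configurations of $p$ points in $S_g$.

\begin{thm}[Harvey, Harer, Ivanov \cite{Hv,Har,Iv}]\label{thm:harer}
\mbox{}
\begin{enumerate}
\item $\teich$ is the interior of a contractible $2\xi$-manifold with boundary $E$, on which $\Gamma$ acts freely and cocompactly, preserving a triangulation. Each point of $E$ has a neighborhood on which some curve has bounded length. There is an equivariant map $\partial E\to\C$ that is a homotopy equivalence.
\item $\Gamma$ is a duality group whose dualizing module is free abelian. Its cohomological dimension is $\xi$ if $g\leq 1$, and is $4g-5$ if $p=0$.
\item $\C$ is simply connected if $\xi\geq 3$.
\end{enumerate}
\end{thm}

{\bf Notation:} The group $\Gamma$ carries a word metric $\rho$ and the pseudo-metric $d(\gamma,\gamma')=d_{\C}(\gamma o,\gamma'o)$, where $o$ is a fixed curve. We identify $\Gamma$ with the orbit of a vertex of $E$. Fix an equivariant retraction of sets $E\to\Gamma$, $x\mapsto\gamma_x$, that is constant on open simplices, and use it to extend $\rho$ and $d$ to $E$. Distances in $\Gamma$ and $E$ refer to $d$ unless we mention $\rho$. A bounded subset of $E$ can therefore be very far from compact.

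We put $|x|=d(1,x)$. For points of $E\cup Z$ we write $(x|y)_w$ for the Gromov product based at $w\in E$, and we omit $w$ when $w=1$. Fix $\delta$ such that $(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta$ always holds.

There is a constant $c$ such that for all $z\in Z$ and $t\geq0$ we can choose $z(t)\in\Gamma$ with $\big||z(t)|-t\big|\leq c$ and $(z(t)|z)\geq t-c$. Any point that satisfies these two inequalities with error $r$ is within a distance of $z(t)$ that depends only on $r$. In particular, for compact $K\subset Z$ and $t\geq 0$, the set $\{z(s)\mid z\in K,\ s\leq t\}$ lies within distance $c'$ of a finite set, where $c'$ depends on neither $K$ nor $t$.

\section{Properties of the Action on the Curve Complex}\label{sec:action}

We begin by replacing the Morse strata with an equivalent sequence of subsets of $Z$.

\begin{defn}
An \emph{$L$-ray} is a sequence $(\gamma_i)_{i\geq0}$ in $\Gamma$ with $\rho(\gamma_i,\gamma_{i+1})\leq L$ and $d(\gamma_i,\gamma_j)\geq |i-j|/L-L$ for all $i,j$. Let $K_L\subset Z$ be the set of endpoints of $L$-rays that start at $1$.
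\end{defn}

The $L$-rays starting at $1$ form a compact space under pointwise convergence, and the endpoint depends continuously on the ray. So $K_L$ is compact. The next lemma collects known facts.

\begin{lem}\label{lem:strata}
\mbox{}
\begin{enumerate}
\item Given $L$ and $r$ there is a $D$ such that, if $\gamma,\gamma'$ lie on $L$-rays starting at $1$ and $d(\gamma,\gamma')\leq r$, then $\rho(\gamma,\gamma')\leq D$.
\item Taking endpoints gives a homeomorphism $\bm\Mod\to\varinjlim K_L$. Under it each stratum lies in some $K_L$, and each $K_L$ lies in some stratum.
\end{enumerate}
\end{lem}

\begin{proof}
For a quasi-geodesic in $(\Gamma,\rho)$ the following are equivalent, with constants that depend only on one another: it is Morse; it has uniformly bounded projections to proper subsurfaces; it is a quasi-geodesic for $d$. See \cite{ABD,DT} and \cite[Section 4]{Cor}. In (1) the proper subsurface distances between $\gamma$ and $\gamma'$ are therefore bounded in terms of $L$, and the distance formula \cite{MM2} bounds $\rho(\gamma,\gamma')$.

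For (2) we may replace $\Mod$ by $\Gamma$. By the corrigendum to \cite{Cor} we may use refined gauges, for which the strata are compact. Each stratum maps continuously to some $K_L$. This map is injective by (1), so it is an embedding. Conversely, $L$-rays are uniformly Morse, so they are asymptotic to uniformly Morse geodesic rays. Hence the two direct systems are interleaved.
\end{proof}

Let $\Delta$ be the $\Delta$-complex whose $j$-simplices, for $j\leq 2\xi+2$, are the ordered $(j+1)$-tuples of elements of $\Gamma$. The next lemma realizes these simplices in $E$ with control on $d$, however far apart the vertices are for $\rho$.

\begin{lem}\label{lem:fill}
There is an equivariant cellular map $\Lambda\colon\Delta\to E$, equal to the identity on $\Gamma$, with the following property. For every $r$ there is an $r'$ such that a simplex whose vertex set has diameter at most $r$ has an image of diameter at most $r'$.
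\end{lem}

\begin{proof}
By Theorem \ref{thm:harer}(1), a shortest curve on $x\in\teich$ is uniformly close to $\gamma_xo$ in $\C$. Along a Teichm\"uller geodesic the shortest curves trace a uniform unparametrized quasi-geodesic \cite{MM1}. Given a sphere in $E$ of diameter at most $r$, push it slightly into $\teich$ and cone it to one of its points along Teichm\"uller geodesics. The resulting disc has diameter bounded in terms of $r$. We now define $\Lambda$ by induction on skeleta, filling one simplex from each orbit in this way.
\end{proof}

It follows that a coarsely continuous function can be made continuous.

\begin{cor}\label{cor:smooth}
For every $r$ there is an $r'$, and for every $D$ there is a $D'$, such that the following holds. Let $U$ be a metrizable space with $\dim U\leq m$ and let $y\colon U\to\Gamma$ be a function. Suppose that every point has a neighborhood whose image has $d$-diameter at most $r$ and $\rho$-diameter at most $D$. Then there is a continuous $F\colon U\to E$ with $d(F(x),y(x))\leq r'$ and $\rho(F(x),y(x))\leq D'$ for all $x$.
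\end{cor}

\begin{proof}
Take a locally finite cover by such neighborhoods, of multiplicity at most $m+1$. Order its members, and label each by a value that $y$ takes on it. A partition of unity gives a map $U\to\Delta$, which we compose with $\Lambda$. The bound for $d$ is Lemma \ref{lem:fill}. The bound for $\rho$ holds because $\Delta$ has only finitely many orbits of simplices of $\rho$-diameter at most $2D$.
\end{proof}

Acylindricity enters only through the following lemma.

\begin{lem}\label{lem:acyl}
For every $r$ there is an $R$ with the following property. Let $x\in\Gamma$, let $K\subset Z$ be compact, and let $K'$ be a compact subset of $Z$ or a single point of $\Gamma$. Then only finitely many $\gamma\in\Gamma$ satisfy both $d(x,\gamma)\leq r$ and $(\gamma z|z')_x\geq R$ for some $z\in K$ and $z'\in K'$.
\end{lem}

\begin{proof}
After translating $K'$ we may assume $x=1$. For such $\gamma,z,z'$, the point $\gamma\cdot z(R)$ is within a distance of $z'(R)$ that depends only on $r$. (If $z'\in\Gamma$, we define $z'(R)$ using a geodesic to $z'$.) So there are finite sets $F,F'\subset\Gamma$, and a constant $r_1\geq r$ depending only on $r$, such that $d(\gamma y,y')\leq r_1$ for some $(y,y')\in F\times F'$. We may take $|y|\geq R-c-c'$ for all $y\in F$.

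If $\gamma_1$ and $\gamma_2$ have the same pair $(y,y')$, then $\gamma_1^{-1}\gamma_2$ moves both $1$ and $y$ by at most $2r_1$. When $R$ is large in terms of $r_1$, acylindricity leaves only finitely many possibilities for this element.
\end{proof}

\section{Cohomology with Bounded Supports}\label{sec:vanishing}

A subgroup of $\Gamma$ is \emph{reducible} if it preserves a nonempty multicurve. Such a subgroup is bounded for $d$. This suggests the following class of coefficients.

\begin{defn}
A $\Gamma$-module $W$ is \emph{soft} if its restriction to each reducible subgroup $H$ is a directed union of coinduced modules $\mathrm{Hom}(\Z H,A)$, with $A$ an abelian group.
\end{defn}

Suppose that $W$ is soft and that $H$ is reducible and has a finite classifying space. Cohomology of $H$ commutes with directed unions, so
\begin{equation}\label{acyclic}
H^k(H;W)=0\quad\text{for } k>0.
\end{equation}
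This remains true if $W$ is twisted by a character $H\to\{\pm1\}$. See \cite{Bro} for the group cohomology used in this section. Our goal is the following.

\begin{thm}\label{thm:vanishing}
If $W$ is soft, then $H^k(\Gamma;W)=0$ for $k>\xi+e$, and $H_j(\Gamma;W)=0$ for $j\leq m$.
\end{thm}

We first deal with the punctures. The point is that $p$ points cannot meet each of $p+1$ disjoint multicurves.

\begin{lem}\label{lem:punctures}
Let $g\geq2$. Let $H<\Gamma_g$ have a finite classifying space and preserve a nonempty multicurve $\alpha$ in $S_g$, and let $\widetilde H$ be its preimage in $\Gamma$. If $W$ is soft and $\chi\colon H\to\{\pm1\}$ is a character, then $H^k(\widetilde H;W\otimes\chi)=0$ for $k>p$.
\end{lem}

\begin{proof}
Over a finite classifying space for $H$ we have a bundle of closed hyperbolic surfaces, in which the geodesic representative of $\alpha$ varies continuously. Choose small numbers $0<\epsilon_0<\dots<\epsilon_p$, and in each fiber let $\alpha_i$ be the set of points at distance $\epsilon_i$ from $\alpha$. The fiberwise configuration space $X$ of $p$ ordered points is a classifying space for $\widetilde H$. It is covered by the open sets $X_0,\dots,X_p$, where $X_i$ consists of the configurations that miss $\alpha_i$.

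Let $X'$ be a component of an intersection of some of the $X_i$. It is a bundle over a finite cover of the base. Its fiber is a product of configuration spaces of disjoint $\pi_1$-injective subsurfaces of $S_g$. So $X'$ is homotopy equivalent to a finite aspherical complex.

By induction using the Fadell--Neuwirth fibrations, the pure braid group of each of these subsurfaces injects into the corresponding pure braid group of $S_g$. Forgetting all the points outside one subsurface at a time, we see that the product of these groups injects into $P$. Thus $\pi_1X'$ injects into $\Gamma$. Its image is reducible, since it preserves some $\alpha_i$.

By \eqref{acyclic}, the cohomology of $X'$ with coefficients in $W\otimes\chi$ is concentrated in degree zero. The Mayer--Vietoris spectral sequence of a cover by $p+1$ sets now gives the result.
\end{proof}

In genus three we need to gain one more degree. Call an orientation-reversing involution $\sigma$ of $S_3$ a \emph{reflection} if it exhibits $S_3$ as the double of a four-holed sphere. Its fixed set $\T^\sigma\subset\T(S_3)$ is the Teichm\"uller space of the four-holed sphere with variable boundary lengths, a cell of real dimension $6$. Its centralizer $H_\sigma$ in $\Gamma_3$ preserves the fixed multicurve and is commensurable with the mapping class group of the four-punctured sphere; see \cite{MS}. Being torsion-free, $H_\sigma$ is a free group of finite rank.

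\begin{lem}\label{lem:three}
Let $V$ be a $\Gamma_3$-module such that $H^1(H_\sigma;V\otimes\chi)=0$ for every reflection $\sigma$ and every character $\chi\colon H_\sigma\to\{\pm1\}$. Then $H^7(\Gamma_3;V)=0$.
\end{lem}

\begin{proof}
We use Borel--Moore homology with local coefficients in $V$. The quotient $M=\T(S_3)/\Gamma_3$ is a complex manifold of dimension $6$, so $H^7(\Gamma_3;V)\cong H_5^{\BM}(M)$.

Let $\mathcal H\subset M$ be the hyperelliptic locus. Its complement is finite over the moduli space of smooth plane quartics, which is an affine variety. So $M\setminus\mathcal H$ is smooth and affine, and it has the homotopy type of a $6$-complex \cite{AF}. Hence $H^{\BM}_5(M\setminus\mathcal H)\cong H^7(M\setminus\mathcal H)=0$, and $H_5^{\BM}(\mathcal H)\to H_5^{\BM}(M)$ is onto.

An element of $\Gamma_3$ that commutes with a hyperelliptic involution fixes each Weierstrass point, and $\Gamma_3$ does not contain the involution itself. So $\mathcal H$ is a finite unbranched cover of the space of configurations $(\infty,0,1,x_1,\dots,x_5)$ in the Riemann sphere. We divide this space into convex cells as in \cite{FN}. A cell records the order, with ties, of the imaginary parts of $0,1,x_1,\dots,x_5$, and the order of the real parts within each tie. Its dimension is $5$ plus the number of distinct nonzero imaginary parts, and the cells of dimension at most $j$ have closed union. Lift these cells to $\mathcal H$. It follows that $H_5^{\BM}(M)$ is generated by the images of the groups $H_5^{\BM}(C)$, where $C$ runs over the $5$-cells. Each $5$-cell is closed in $M$.

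On a $5$-cell $C$ all the $x_i$ are real. Complex conjugation is then a reflection of the curve $y^2=x(x-1)\prod(x-x_i)$. So a lift of $C$ to Teichm\"uller space lies in some $\T^\sigma$. Put $N=\T^\sigma/H_\sigma$. The translates of $\T^\sigma$ form a locally finite family, so $N\to M$ is proper, and the inclusion of $C$ factors through proper maps $C\to N\to M$. Since $N$ is an aspherical $6$-manifold, Poincar\'e duality gives
$$H_5^{\BM}(N)\cong H^1(H_\sigma;V\otimes\chi)=0,$$
where $\chi$ is the orientation character. Thus $H_5^{\BM}(M)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
We start with cohomology. If $g\leq1$, then $\Gamma$ has cohomological dimension $\xi$ and there is nothing to prove. Let $g\geq2$. Lemma \ref{lem:punctures} with $H$ trivial shows that $H^k(P;W)=0$ for $k>p$. By the spectral sequence of \eqref{birman}, $H^k(\Gamma;W)=0$ for $k>4g-5+p=\xi+g-2$.

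The only remaining case is $g=3$ and $k=7+p$. Here $H^k(\Gamma;W)\cong H^7(\Gamma_3;V)$, where $V=H^p(P;W)$. For a reflection $\sigma$ the group $H_\sigma$ is free, so the spectral sequence of $1\to P\to\widetilde H_\sigma\to H_\sigma\to1$ degenerates. Hence $H^1(H_\sigma;V\otimes\chi)$ is a subgroup of $H^{p+1}(\widetilde H_\sigma;W\otimes\chi)$, which vanishes by Lemma \ref{lem:punctures}. Lemma \ref{lem:three} now applies.

We turn to homology. Let $H<\Gamma$ be the stabilizer of a simplex of $\C$. Up to finite index, $H$ is an extension of a product of mapping class groups by a free abelian group of twists. It is therefore a duality group with free abelian dualizing module \cite{Har}. Its dimension is at least $\xi$, since it contains $\Z^\xi$.

If $F$ is a finite free resolution of $\Z$ over $\Z H$, then
$$F\otimes_H\mathrm{Hom}(\Z H,A)\cong\mathrm{Hom}(\mathrm{Hom}_H(F,\Z H),A).$$
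By the universal coefficient theorem this complex has no homology in degrees below $\xi$. So $H_j(H;W)=0$ for $j<\xi$, and the same holds after a sign twist.

Put $M=E/\Gamma$. By Theorem \ref{thm:harer}(1), $H_*(\partial M;W)$ is the equivariant homology of $\C$. The spectral sequence of the action on $\C$ therefore gives $H_j(\partial M;W)=0$ for $j<\xi$. For $j\leq m$ it follows that $H_j(\Gamma;W)$ injects into $H_j(M,\partial M;W)\cong H^{2\xi-j}(\Gamma;W)$. This group vanishes because $2\xi-j>\xi+e$.
\end{proof}

We will use the theorem in the following geometric form. Chains and cochains on $E$ are simplicial with integer coefficients.

\begin{cor}\label{cor:supports}
\mbox{}
\begin{enumerate}
\item There is an $R$ such that every cocycle $w$ on $E$ of degree greater than $\xi+e$ is the coboundary of a cochain supported within distance $R$ of the support of $w$.
\item The complex of possibly infinite chains on $E$ with bounded support has no homology in degrees $0,\dots,m$.
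\end{enumerate}
\end{cor}

\begin{proof}
Given a family $(A_\lambda)$ of subsets of $E$, let $W$ consist of the integer-valued functions $u(\lambda,\gamma)$ for which there is an $R$ such that $u(\lambda,\gamma)\neq0$ implies $d(\gamma,A_\lambda)\leq R$. The group $\Gamma$ acts on $W$ by right translation in $\gamma$.

A reducible subgroup $H$ is bounded. So $W$ is the union over $R$ of the $H$-modules of all functions supported on $\{(\lambda,\gamma)\mid d(\gamma H,A_\lambda)\leq R\}$. These modules are coinduced, and hence $W$ is soft.

An equivariant cochain on $E$ with values in $W$ is the same as a family of cochains $(w_\lambda)$ with $w_\lambda$ supported uniformly close to $A_\lambda$. Chains have the same description. For (1), let $\lambda$ run over all cocycles of a given degree and let $A_\lambda$ be the support of $\lambda$. For (2), take the family consisting of the single set $\{1\}$.
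\end{proof}

\section{Compact Sets of Ending Laminations}\label{sec:compact}

\subsection{Dimension}
The first half of Corollary \ref{cor:supports} bounds the dimension of the strata.

\begin{prop}\label{prop:dim}
Every compact $K\subset Z$ has dimension at most $\xi-1+e$.
\end{prop}

\begin{proof}
Put $k=\xi+e+1$. Since $K$ is finite-dimensional, Alexandrov's theorem \cite{Dra} reduces the claim to showing that $\check H^{k-1}(K,A;\Z)=0$ for every closed $A\subset K$. This group is isomorphic to $\check H^k(Y,Y_0;\Z)$, where
$$Y=K\times[1,2],\qquad Y_0=(A\times[1,2])\cup(K\times\{1,2\}).$$
Represent a class by an Alexander--Spanier cocycle. This is a function $u$ on $(k+1)$-tuples in $Y$ such that, for some $\epsilon>0$, its coboundary vanishes on tuples of diameter less than $\epsilon$, and $u$ vanishes on such tuples in $Y_0$.

For $t>0$ define $\psi\colon Y\to\Gamma$ by $\psi(z,s)=z(st)$. There is an $r$, independent of $t$, such that $Y$ has an open cover by sets whose $\psi$-images have diameter at most $r$. Call a tuple \emph{small} if it lies in a member of this cover. Let $R$ exceed the constant $r'$ of Lemma \ref{lem:fill}, the constant of Corollary \ref{cor:supports}(1), and the diameters of the simplices of $E$. Now fix $t$ so large that points of $Y$ whose $\psi$-images are within $30R$ are less than $\epsilon$ apart.

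For each vertex $v$ of $E$ within $10R$ of $\psi(Y)$, choose $\theta(v)\in Y$ with $d(v,\psi\theta(v))\leq10R$. Take $\theta(v)\in Y_0$ whenever $v$ is within $10R$ of $\psi(Y_0)$. Define $\theta$ arbitrarily on the other vertices. After ordering the vertices of $E$ we obtain a cochain $w=\theta^*u$. Its coboundary vanishes within $9R$ of $\psi(Y)$, and $w$ itself vanishes within $9R$ of $\psi(Y_0)$.

Apply Corollary \ref{cor:supports}(1) to the coboundary of $w$. This gives a cocycle that agrees with $w$ within $6R$ of $\psi(Y)$. By a second application, that cocycle is the coboundary of a cochain $w'$ which vanishes within $3R$ of $\psi(Y_0)$.

Consider the chain map $\Phi=\theta_*\Lambda_*\psi_*$ on small tuples. There $u\circ\Phi$ is the coboundary of $w'\circ\Lambda_*\psi_*$, a cochain that vanishes on small tuples in $Y_0$. To a small tuple $\tau$ assign the complex of all tuples in the set
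$$\tau\cup\{\theta(v)\mid d(v,\psi(\tau))\leq R\}.$$
This is an acyclic carrier for both $\Phi$ and the identity. Any two points of the set are less than $\epsilon$ apart, and the set lies in $Y_0$ if $\tau$ does. So on small tuples $u$ and $u\circ\Phi$ differ by a relative coboundary, and the class of $u$ is zero.
\end{proof}

\subsection{General position}
The second half of Corollary \ref{cor:supports} lets us move $m$-dimensional families very far for $\rho$ while moving them a bounded amount for $d$. We need this for chains in dimension $m$ and for maps in dimension two.

\begin{lem}\label{lem:push}
There is an $r$ such that the following hold for every finite subcomplex $Y\subset E$.
\begin{enumerate}
\item There is an augmentation-preserving chain map $\Theta$ on the finite chains of $E^{(m)}$ that sends each simplex to a finite chain which is within distance $r$ of it and disjoint from $Y$.
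\item If $m\geq2$, there is a map $\Theta\colon Y^{(2)}\to E^{(2)}\setminus Y$ that moves points by at most $r$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The finite chains form a complex of finitely generated free $\Z\Gamma$-modules. By Corollary \ref{cor:supports}(2) there are equivariant homomorphisms $s$, from finite $j$-chains to $(j+1)$-chains with bounded support, such that $\partial s+s\partial=\mathrm{id}$ for $j\leq m$. By equivariance, $s(\tau)$ lies uniformly close to $\tau$. Let $s'(\tau)$ be the finite chain formed by the terms of $s(\tau)$ whose closed simplices meet $Y$. Put
$$\Theta=\mathrm{id}-\partial s'-s'\partial=\partial(s-s')+(s-s')\partial.$$
The first expression shows that $\Theta$ is an augmentation-preserving chain map with finite values. The second shows that its values miss $Y$.

(2) Since $\C$ is simply connected, there is an equivariant map $\alpha\colon E^{(2)}\to\C$. We view its values as weighted multicurves of total weight one. Choose also an equivariant map $X\colon E^{(2)}\to\teich$. Let $\Theta_t(x)$ be the Fenchel--Nielsen deformation of $X(x)$ that makes $ta$ full twists about each component of $\alpha(x)$ of weight $a$.

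For $x$ in a compact fundamental set we have $\Theta_t(x)=\gamma X'$. Here $X'$ lies in a fixed compact set, and $\gamma\in\Gamma$ is a multitwist about one of finitely many multicurves. The largest exponent of $\gamma$ tends to infinity with $t$, uniformly in $x$. Hence $d(x,\Theta_t(x))$ is bounded independently of $x$ and $t$, while $\rho(x,\Theta_t(x))\to\infty$ uniformly. Take a cellular approximation to $\Theta_t$ for large $t$.
\end{proof}

We now transfer this to the boundary.

\begin{lem}\label{lem:local}
Let $K\subset Z$ be compact. Then $Z\setminus K$ is dense. Moreover, every neighborhood $U$ of a point of $Z$ contains a neighborhood $V$ of that point such that every map $S^j\to V\setminus K$ with $j<m$ is null-homotopic in $U\setminus K$.
\end{lem}

\begin{proof}
Let $f\colon Q\to Z$ be a map of a finite complex of dimension at most $m$, and let $\eta>0$. We claim that for every sufficiently fine subdivision of $Q$ there is an augmentation-preserving chain map to the singular chains of $Z\setminus K$ that sends each simplex $\tau$ into the $\eta$-neighborhood of $f(\tau)$. If $m\geq2$ and $\dim Q\leq2$, we claim also that $f$ is $\eta$-close to a map into $Z\setminus K$.

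By Theorem \ref{thm:gabai} there is an equivariant map $\Psi_0\colon E^{(m)}\to Z$. Choose a compact $K^*\subset Z$ with $\Psi_0(x)\in\gamma_xK^*$ for all $x$. Given $t$, subdivide $Q$ so that $(f(q)|f(q'))\geq t$ whenever $q,q'$ lie in one simplex. Send each vertex $v$ to $x_v=f(v)(t)$, and use $\Lambda$ to extend this to a cellular map $F\colon Q\to E$. By Lemmas \ref{lem:fill} and \ref{lem:push}, there is an $r$ such that $\Theta F(\tau)$ lies within $r$ of $x_v$ whenever $v$ is a vertex of $\tau$. This $r$ is independent of $t$ and of the complex $Y$ used to define $\Theta$.

Let $R$ be given by Lemma \ref{lem:acyl} for this $r$. Call $\gamma$ \emph{exceptional} if for some vertex $v$ we have $d(x_v,\gamma)\leq r$ and $(\gamma z|z')_{x_v}\geq R$ for some $z\in K^*$ and $z'\in K\cup\{1\}$. There are finitely many exceptional elements. Choose $Y$ to contain $F(Q)$ and all points $x$ for which $\gamma_x$ is exceptional.

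Every point $z$ of $\Psi_0\Theta F(\tau)$ then lies outside $K$ and satisfies $(z|1)_{x_v}<R$. This inequality gives $(z|f(v))\geq t-R'$, with $R'$ independent of $t$. Taking $t$ large proves both claims. In particular $Z\setminus K$ is dense.

Choose $V\subset U$ so that reduced cycles in $V$ of dimension less than $m$ bound in $U$. Let $a$ be such a cycle in $V\setminus K$. Represent a chain in $U$ that bounds $a$ by a map of a finite complex, and apply the first claim. We get a chain in $U\setminus K$ whose boundary is the image of a subdivision of $a$ under a chain map close to the identity. If $\eta$ is small, the remarks after Theorem \ref{thm:gabai} show that this boundary is homologous to $a$ in a small neighborhood of the support of $a$, and hence in $U\setminus K$. So $V\setminus K\to U\setminus K$ is zero on reduced homology in degrees less than $m$. If $m\geq2$, the same argument with the second claim makes it trivial on fundamental groups.

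Finally we use the local Hurewicz theorem \cite[Theorem 0.8.3]{DV}. It says that if $j\geq2$ and $V'\subset U_0\subset\dots\subset U_j$ are open sets such that $H_j(V')\to H_j(U_0)$ is trivial and $\pi_i(U_i)\to\pi_i(U_{i+1})$ is trivial for all $i<j$, then $\pi_j(V')\to\pi_j(U_j)$ is trivial. Apply it to the complements of $K$ in nested neighborhoods. The lemma follows by induction on $j$.
\end{proof}

\begin{prop}\label{prop:avoid}
Let $K\subset Z$ be a countable union of compact sets and let $0\leq j\leq m$. Every map $\partial D^j\to Z$ extends to a map $D^j\to Z$ that sends the open disc into $Z\setminus K$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:gabai} the space of extensions is nonempty, and it is complete in the uniform metric. Fix a compact $K'\subset K$ and a closed round disc $D'$ in the interior of $D^j$. By the Baire category theorem it suffices to show that the extensions $f$ with $f(D')\cap K'=\emptyset$ form a dense open set.

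Openness is clear. Given an extension $f$, triangulate $D'$ finely and move the images of the vertices slightly, off $K'$. Extend over the skeleta using Lemma \ref{lem:local}, which holds uniformly near the compact set $f(D')$. This gives a map $f'\colon D'\to Z\setminus K'$ as close to $f$ as we like. On $\partial D'$ the two maps are joined by a small homotopy, which we insert in a thin collar outside $D'$.
\end{proof}

\section{The Morse Boundary}\label{sec:morse}

\subsection{Uniformly Morse embeddings}
By Lemma \ref{lem:strata}, the Key Lemma is a consequence of the following statement.

\begin{thm}\label{thm:extend}
Let $B$ be a compactum with $\dim B\leq m$, let $A\subset B$ be closed, and let $f\colon A\to K_L$ be continuous. Then for some $L'$ there is a continuous extension $\bar f\colon B\to K_{L'}$ that maps $B\setminus A$ injectively into $K_{L'}\setminus K_L$.
\end{thm}

The discs given by Proposition \ref{prop:avoid} need not contain any Morse directions, so we use them only to steer. We fix finitely many of them, up to the action of $\Gamma$. A family of points in $E$ moves towards one of these discs for a bounded time, and then it chooses again. Finiteness bounds the length of each step for $\rho$, while each step makes definite progress for $d$. It is important that the discs are chosen before the step length.

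\begin{proof}
Put $U=B\setminus A$ and fix a metric on $B$.

\medskip
\emph{STEP 1: The steering discs.} Suppose that each vertex of $E$ lies in at most $\nu$ simplices. Let $J_0,J_1$ be disjoint finite sets of \emph{colors}, each with more than $(m+1)\nu$ elements. Let $Q$ be the simplicial complex with vertex set $E^{(0)}\times(J_0\sqcup J_1)$ in which a set of at most $m+1$ vertices spans a simplex when their first coordinates span a simplex of $E$. A simplex of $Q$ \emph{lies over} $x\in E$ if these first coordinates are vertices of the smallest simplex containing $x$.

The group $\Gamma$ acts freely on the simplices of $Q$, with finitely many orbits. List the orbits in order of dimension and apply Proposition \ref{prop:avoid} to a representative of each in turn. We obtain an equivariant map $\Psi\colon Q\to Z$ such that the image of each open simplex misses $\Gamma K_L$ and misses the images of all open simplices in other orbits. In particular, closed simplices with no color in common have disjoint images.

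We claim that for every $r$ there is an $N(r)$ with the following property.
\begin{itemize}
\item[$(*)$] Let $\tau$ lie over $x$ and let $z\in\Psi(\tau)$. Then $(z|z')_x\leq N(r)$ in each of two cases:
\begin{itemize}
\item $z'\in\Psi(\tau')$, where $\tau'$ lies over a point $x'$ with $d(x,x')\leq r$ and shares no color with $\tau$;
\item $z'\in\gamma K_L$, where $d(x,\gamma)\leq r$.
\end{itemize}
\end{itemize}
To see this, translate so that $\gamma_x=1$. There are then finitely many possibilities for $\tau$ and for $\gamma_{x'}^{-1}\tau'$. Lemma \ref{lem:acyl} gives a bound for all but finitely many $\gamma_{x'}$ and $\gamma$. In each remaining case $z$ and $z'$ range over disjoint compact sets, so their Gromov product is bounded.

\medskip
\emph{STEP 2: Colors that point away from the basepoint.} Put $R_0=N(0)+\delta$. Call a simplex $\tau$ over $x$ \emph{bad at $x$} if $(z|1)_x>R_0$ for some $z\in\Psi(\tau)$. This depends only on the open simplex of $E$ that contains $x$. By $(*)$, any two simplices that are bad at $x$ share a color.

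For each open simplex of $E$ at which there is a bad simplex, choose one, and forbid its colors at every vertex of that simplex of $E$. At most $(m+1)\nu$ colors are forbidden at a vertex $v$. So we can pick colors $j_0(v)\in J_0$ and $j_1(v)\in J_1$ that are not forbidden. A simplex over $x$ all of whose vertices have the form $(v,j_0(v))$ or $(v,j_1(v))$ is then not bad at $x$.

\medskip
\emph{STEP 3: The starting position.} If $A$ is empty, let $F_0\colon U\to E$ be constant with value $1$. Otherwise choose for each $x\in U$ a nearest point $a(x)\in A$. Since $f$ is uniformly continuous, there is a continuous $t\colon U\to[0,\infty)$ such that $t(x)\to\infty$ as $\dist(x,A)\to0$, and
$$(f(a)|f(a'))\geq t(x)\quad\text{whenever } a,a'\in A \text{ and }\dist(a,a')\leq4\dist(x,A).$$
Choose an $L$-ray from $1$ to $f(a(x))$, and let $y(x)$ be a point on it nearest to $f(a(x))(t(x))$. The distance between these two points is bounded in terms of $L$. So $y$ has uniformly bounded $d$-diameter on small open sets. By Lemma \ref{lem:strata}(1) the same is true for $\rho$. Corollary \ref{cor:smooth} gives a continuous $F_0\colon U\to E$ at bounded $\rho$-distance from $y$.

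\medskip
\emph{STEP 4: Moving outwards.} Choose pairs $(A_i,B_i)_{i\geq0}$ of disjoint compact subsets of $U$ such that, for any distinct $x,x'\in U$, there are infinitely many $i$ with $x\in A_i$ and $x'\in B_i$. Let $T$ be a large number, to be fixed at the end. We construct continuous maps $G_i\colon U\to Z$ and $F_{i+1}\colon U\to E$ by induction. With
$$h_i(x)=\max\{2(i+1)T,\ |F_i(x)|+T\},$$
they will satisfy, at every point of $U$,
\begin{gather}
(F_i|G_i)\geq|F_i|-R,\qquad (F_{i+1}|G_i)\geq h_i-R,\qquad \big||F_{i+1}|-h_i\big|\leq R,\label{step1}\\
\rho(F_i,F_{i+1})\leq D.\label{step2}
\end{gather}
Here $R$ is independent of $i$ and $T$, while $D$ depends on $T$ but not on $i$. We assume $T\geq 2R+\delta$.

Suppose that $F_i$ is given. Take a locally finite open cover of $U$ of multiplicity at most $m+1$, such that $F_i$ maps each member $O$ into the open star of a vertex $v_O$, and no member meets both $A_i$ and $B_i$. Assign to $O$ the vertex $(v_O,j_1(v_O))$ if $O$ meets $B_i$, and the vertex $(v_O,j_0(v_O))$ otherwise. A partition of unity gives a map $U\to Q$. Let $G_i$ be its composition with $\Psi$.

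Thus $G_i(x)$ is in the image of a simplex that lies over $F_i(x)$. This simplex has its colors in $J_0$ if $x\in A_i$, and in $J_1$ if $x\in B_i$. By Step 2,
\begin{equation}\label{forward}
(G_i(x)|1)_{F_i(x)}\leq R_0,
\end{equation}
which gives the first inequality of \eqref{step1}.

Write $G_i(x)=\gamma z$ with $\gamma=\gamma_{F_i(x)}$. Then $z$ lies in a compact set $K^*$ that depends only on $\Psi$. By induction $|F_i(x)|\geq2iT-R$, so the number $s=h_i(x)-|F_i(x)|$ lies in $[T,3T]$. Fix a finite subset of $\Gamma$ that comes within $c'$ of every point $z(s)$ with $z\in K^*$ and $s\leq3T$. Choose an element $\gamma'$ of this set within $c'$ of $z(s)$, and put $y_i(x)=\gamma\gamma'$.

The distance $\rho(F_i(x),y_i(x))$ is bounded in terms of $T$. By \eqref{forward}, the point $y_i(x)$ is within a distance of $G_i(x)(h_i(x))$ that depends only on $R_0$. Now $G_i$ is continuous, and $h_i$ varies locally by at most the diameter of a star in $E$. So on small open sets $y_i$ has $d$-diameter bounded independently of $T$, and $\rho$-diameter bounded in terms of $T$. Corollary \ref{cor:smooth} gives a map $F_{i+1}$ that satisfies \eqref{step1} and \eqref{step2}.

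\medskip
\emph{STEP 5: The limit.} By \eqref{step1} we have $|F_{i+1}|\geq|F_i|+T-R$ and $(F_i|F_{i+1})\geq|F_i|-R-\delta$. Any finite sequence of points satisfies $(x_0|x_k)\geq\min_j\{(x_{j-1}|x_j)-j\delta\}$. Hence $(F_i|F_k)\geq|F_i|-R-2\delta$ for all $k>i$. So $F_i(x)$ converges to a point $\bar f(x)\in Z$, and
\begin{equation}\label{limit}
(F_i|\bar f)\geq|F_i|-R',\qquad (G_i|\bar f)\geq h_i-R',
\end{equation}
where $R'$ is independent of $i$ and $T$.

The second inequality shows that $G_i\to\bar f$ uniformly, so $\bar f$ is continuous on $U$. If $A$ is nonempty, the first inequality with $i=0$ shows that $(\bar f(x)|f(a(x)))\to\infty$ as $x$ approaches $A$. So setting $\bar f=f$ on $A$ gives a continuous map on $B$.

For $x\in U$, follow the $L$-ray of Step 3 from $1$ to $y(x)$, and then continue along $\gamma_{F_0(x)},\gamma_{F_1(x)},\dots$. (Omit the first part if $A$ is empty.) By \eqref{step2} the steps of this sequence are bounded for $\rho$. The function $|\cdot|$ increases along it at a linear rate, up to an additive error. All these bounds are independent of $x$, so the sequence is an $L'$-ray for some fixed $L'\geq L$. Thus $\bar f(B)\subset K_{L'}$.

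\medskip
\emph{STEP 6: Injectivity.} Fix $x\in U$. As long as $|F_i(x)|-2iT$ exceeds $T$, it drops by at least $T-R$ at each step. Once it is at most $T$, we have $h_i(x)=2(i+1)T$. Hence
\begin{equation}\label{sync}
\big||F_i(x)|-2iT\big|\leq R\quad\text{for all large } i.
\end{equation}

Suppose that $\bar f(x)=\bar f(x')=z$ for distinct $x,x'\in U$. Choose a large $i$ with $x\in A_i$ and $x'\in B_i$. By \eqref{limit} and \eqref{sync}, both $F_i(x)$ and $F_i(x')$ are close to $z(2iT)$. So $d(F_i(x),F_i(x'))\leq r$ for a constant $r$ independent of $T$. The same inequalities give
$$(G_i(x)|G_i(x'))_{F_i(x)}\geq(G_i(x)|G_i(x'))-|F_i(x)|\geq2T-R-R'-\delta.$$
By the choice of colors and $(*)$, the left side is at most $N(r)$. This is impossible if $T$ is large.

Suppose instead that $\bar f(x)=z\in K_L$. For large $i$, an $L$-ray from $1$ to $z$ contains a point $\gamma$ with $d(\gamma,F_i(x))\leq r'$, where $r'$ depends on $L$ but not on $T$. The tail of that ray shows that $z\in\gamma K_L$. Then $(*)$, \eqref{limit} and \eqref{sync} give
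$$N(r')\geq(G_i(x)|z)_{F_i(x)}\geq2T-R-R'.$$
This too is impossible if $T$ is large. None of the lower bounds that we have imposed on $T$ depends on $T$, $x$ or $x'$, so we may fix $T$ to satisfy them all.
\end{proof}

\subsection{The homeomorphism type}
Call an increasing sequence of compacta $X_1\subset X_2\subset\cdots$ \emph{$n$-universal} if it has the following two properties. Each $X_i$ has dimension at most $n$. Every embedding into some $X_i$ of a closed subset of a compactum $B$ with $\dim B\leq n$ extends to an embedding of $B$ into some $X_j$. The next argument is the one that Sakai \cite{Sak} used to characterize $\varinjlim\mathbb R^n$.

\begin{prop}\label{prop:menger}
The direct limit of any $n$-universal sequence is homeomorphic to every $\omega$-Menger space of dimension $n$.
\end{prop}

\begin{proof}
We use two results of Bestvina \cite{Bes}. Let $A$ be a closed subset of a compactum $B$ with $\dim B\leq n$. Then every map $A\to\mu^n$ extends over $B$. If the map is an embedding onto a $Z$-set, then the extension can be chosen to be one too. It follows that sequences $(M_i)$ as in the introduction exist. It also follows that they are $n$-universal, since a compact subset of $M_i$ is a $Z$-set in $M_{i+1}$.

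Now let $(X_i)$ and $(Y_j)$ be $n$-universal. Embed $X_1$ in some $Y_{j_1}$. Extend the inverse of this embedding to an embedding of $Y_{j_1}$ in some $X_{i_2}$ with $i_2>1$. Extend the inverse of the new embedding to an embedding of $X_{i_2}$ in some $Y_{j_2}$ with $j_2>j_1$, and continue in this way. The embeddings in each direction extend one another, and they define mutually inverse continuous maps between the direct limits.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By \cite[Theorem 4.12]{Cor} and Lemma \ref{lem:strata},
$$\bm\teich\cong\bm\Mod\cong\varinjlim K_L.$$
Every compact subset of this direct limit lies in some $K_L$, so it has dimension at most $\xi-1+e$ by Proposition \ref{prop:dim}. By Theorem \ref{thm:extend} with $A=\emptyset$, every compactum of dimension at most $\xi-1-e$ embeds. For $g\geq4$ these two numbers are $4g+p-6$ and $2g+p-2$.

For $g\leq3$ both numbers equal $\xi-1=3g+p-4$, which proves (1). Proposition \ref{prop:dim} and Theorem \ref{thm:extend} then say that the sequence $(K_L)$ is $(\xi-1)$-universal, so Proposition \ref{prop:menger} identifies its direct limit. The limit depends only on $\xi$, and by (1) it determines $\xi$. This proves (2).
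\end{proof}

\begin{rem}\label{rem:higher}
The hypothesis $g\leq3$ was used only in the cohomological half of Theorem \ref{thm:vanishing}. If for some surface of higher genus $H^k(\Gamma;W)$ vanishes for all soft $W$ and all $k>\xi$, then the same proof shows that its Morse boundary is the $\omega$-Menger space of dimension $\xi-1$. We do not know whether this vanishing holds for any $g\geq4$.
\end{rem}

\begin{thebibliography}{CCS23}

\bibitem[ABD21]{ABD} C.~Abbott, J.~Behrstock, and M.~G. Durham, \emph{Largest acylindrical actions and stability in hierarchically hyperbolic groups}, Trans. Amer. Math. Soc. Ser. B \textbf{8} (2021).

\bibitem[AF59]{AF} A.~Andreotti and T.~Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. \textbf{69} (1959).

\bibitem[BB19]{BB} M.~Bestvina and K.~Bromberg, \emph{On the asymptotic dimension of the curve complex}, Geom. Topol. \textbf{23} (2019).

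\bibitem[Bes88]{Bes} M.~Bestvina, \emph{Characterizing $k$-dimensional universal Menger compacta}, Mem. Amer. Math. Soc. \textbf{71} (1988), no.~380.

\bibitem[BM91]{BM} M.~Bestvina and G.~Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem[Bow08]{Bow} B.~H. Bowditch, \emph{Tight geodesics in the curve complex}, Invent. Math. \textbf{171} (2008).

\bibitem[Bro82]{Bro} K.~S. Brown, \emph{Cohomology of groups}, Springer, 1982.

\bibitem[CCS23]{CCS} R.~Charney, M.~Cordes, and A.~Sisto, \emph{Complete topological descriptions of certain Morse boundaries}, Groups Geom. Dyn. \textbf{17} (2023).

\bibitem[CH17]{CoH} M.~Cordes and D.~Hume, \emph{Stability and the Morse boundary}, J. Lond. Math. Soc. \textbf{95} (2017).

\bibitem[CH24]{CH} J.~Chaika and S.~Hensel, \emph{Path-connectivity of thick laminations, and Markov processes with thick limit sets}, arXiv:2410.22518.

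\bibitem[Cor17]{Cor} M.~Cordes, \emph{Morse boundaries of proper geodesic metric spaces}, Groups Geom. Dyn. \textbf{11} (2017); with a corrigendum by M.~Cordes, A.~Sisto, and S.~Zbinden, arXiv:1502.04376.

\bibitem[Dra01]{Dra} A.~N. Dranishnikov, \emph{Cohomological dimension theory of compact metric spaces}, Topology Atlas Invited Contributions \textbf{6} (2001).

\bibitem[DT15]{DT} M.~G. Durham and S.~J. Taylor, \emph{Convex cocompactness and stability in mapping class groups}, Algebr. Geom. Topol. \textbf{15} (2015).

\bibitem[DV09]{DV} R.~J. Daverman and G.~A. Venema, \emph{Embeddings in manifolds}, Amer. Math. Soc., 2009.

\bibitem[FM12]{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem[FN62]{FN} R.~Fox and L.~Neuwirth, \emph{The braid groups}, Math. Scand. \textbf{10} (1962).

\bibitem[Gab14]{Gab} D.~Gabai, \emph{On the topology of ending lamination space}, Geom. Topol. \textbf{18} (2014), 2683--2745.

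\bibitem[Har81]{Hv} W.~J. Harvey, \emph{Boundary structure of the modular group}, Riemann surfaces and related topics, Ann. of Math. Stud. 97, 1981.

\bibitem[Har86]{Har} J.~L. Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. \textbf{84} (1986).

\bibitem[HP11]{HP} S.~Hensel and P.~Przytycki, \emph{The ending lamination space of the five-punctured sphere is the N\"obeling curve}, J. Lond. Math. Soc. \textbf{84} (2011), 103--119.

\bibitem[Hu65]{Hu} S.-T. Hu, \emph{Theory of retracts}, Wayne State Univ. Press, 1965.

\bibitem[Iva02]{Iv} N.~V. Ivanov, \emph{Mapping class groups}, Handbook of geometric topology, North-Holland, 2002.

\bibitem[Kla99]{Kla} E.~Klarreich, \emph{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, preprint, 1999.

\bibitem[LS14]{LS} C.~J. Leininger and S.~Schleimer, \emph{Hyperbolic spaces in Teichm\"uller spaces}, J. Eur. Math. Soc. \textbf{16} (2014).

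\bibitem[MM99]{MM1} H.~A. Masur and Y.~N. Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. \textbf{138} (1999).

\bibitem[MM00]{MM2} H.~A. Masur and Y.~N. Minsky, \emph{Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[MS75]{MS} A.~M. Macbeath and D.~Singerman, \emph{Spaces of subgroups and Teichm\"uller space}, Proc. London Math. Soc. \textbf{31} (1975).

\bibitem[Sak84]{Sak} K.~Sakai, \emph{On $\mathbb R^\infty$-manifolds and $Q^\infty$-manifolds}, Topology Appl. \textbf{18} (1984).

\bibitem[Zbi22]{Zb} S.~Zbinden, \emph{Morse boundaries of $3$-manifold groups}, arXiv:2212.08368.

\end{thebibliography}

\end{document}
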